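# Quadratic Weyl group multiple Dirichlet series of type $D_4^{(1)}$ twisted by automorphic forms on $\mathrm{GL}(4)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** To every isobaric automorphic representation of $\mathrm{GL}(4)$ over $\mathbb F_q(T)$, $q$ odd, we attach a multiple Dirichlet series of type $D_4^{(1)}$. We continue it meromorphically to the interior of the complexified Tits cone, with an explicit denominator. The untwisted case is due to Diaconu, Paşol and Popa. For every odd $q$, we deduce power-saving asymptotics for the first moment of quadratic twists on $\mathrm{GL}(4)$, and for the second and mixed moments of quadratic twists of elliptic curves.

## 1. Introduction

Diaconu, Paşol and Popa [DPP] proved that the axiomatic quadratic series of type $D_4^{(1)}$ over $\mathbb F_q(T)$, $q\equiv1 \pmod 4$, is meromorphic in the interior of the complexified Tits cone. That series averages products of four quadratic Dirichlet $L$-functions, which are the quadratic twists of the most degenerate $L$-function on $\mathrm{GL}(4)$. We prove the same continuation for all automorphic $L$-functions on $\mathrm{GL}(4)$, cuspidal ones included, and for all odd $q$.

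We first recall what was known. Affine series were constructed by Bucur and Diaconu [BD] and by Whitehead [Wh]. The continuation in [DPP] comes from the identity
$$Z=\prod_{n\ge1}(1-q\mathbf x^{(2n-1)\delta})^{-2}\cdot Z_W^{\rm CG},$$
where $Z_W^{\rm CG}$ is the Chinta–Gunnells average. Popa and Walsh [PW] expand series twisted by characters in terms of such averages, and continue the individual averages. For a cusp form on $\mathrm{GL}(4)$ only two variables remain, and no such expansion is known.

Let $S\in\mathbb F_q[T]$ be monic and square-free, and let $U\subset\mathbb A^1$ be the complement of its zeros. Let $E_0,E_1,\dots,E_t$ be irreducible lisse sheaves on $U$ with determinants of finite order, of ranks $1,r_1,\dots,r_t$, where $r_1+\dots+r_t=4$. By Lafforgue [Laf], such sheaves are pure of weight $0$ and correspond to cuspidal automorphic representations. *The ramification is arbitrary.* For $\mathbf x=(x_1,\dots,x_t,y)$, put
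$$Z(\mathbf x)=\sum H(m_1,\dots,m_t,d)\,x_1^{\deg m_1}\cdots x_t^{\deg m_t}y^{\deg d},$$
summed over monic polynomials prime to $S$. If $m=m_1\cdots m_t$ and $md$ is square-free, then
$$H=|md|^{-1/2}\chi_d(m)\lambda_0(d)\prod_a\lambda_a(m_a),$$
where $\lambda_a$ denotes the Dirichlet coefficients of $E_a$. The other coefficients are defined in §3.2, following Sawin [Sa]. For $S=1$ and trivial sheaves, $Z$ is the series of [DPP].

Group the four outer nodes of $D_4^{(1)}$ into blocks of sizes $r_1,\dots,r_t$, and let $\alpha_5$ be the central node. A root $\alpha=\sum k_i\alpha_i$ is then a weight of
$$G=\mathrm{GL}(r_1)\times\dots\times \mathrm{GL}(r_t)\times \mathrm{GL}(1).$$
It defines a monomial $\mathbf x^\alpha$; for example $\mathbf x^\delta=x_1^{r_1}\cdots x_t^{r_t}y^2$. The tuple $E=(E_1,\dots,E_t,E_0)$ turns each representation of $G$ into a lisse sheaf. Let $\mathcal S_\alpha$ be the sheaf given by the irreducible representation of extremal weight $2\alpha$, and put $V_\alpha=H^0(U_{\overline{\mathbb F}_q},\mathcal S_\alpha)$.

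**Theorem 1.1.** — *For every odd $q$, the series $Z(\mathbf x)$ continues meromorphically to $\Omega=\{\mathbf x\in\mathbb C^{t+1}:|\mathbf x^\delta|<1\}$. More precisely, there are signs $\varepsilon_\alpha$, independent of $E$ and equal to $1$ if $q\equiv1\pmod4$, such that*
$$\prod_\alpha\det\big(1-\varepsilon_\alpha q\,\mathbf x^{2\alpha}\,\mathrm{Frob}\mid V_\alpha\big)\cdot Z(\mathbf x)$$
*is holomorphic in $\Omega$. Here $\alpha$ runs over the positive real roots, up to permutations within the blocks. If the $E_a$ are geometrically irreducible, the factors with $k_5\le1$ and $\operatorname{rank}\mathcal S_\alpha>1$ may be omitted.*

For trivial sheaves the product is $\prod(1-q\mathbf x^{2\alpha})$, the denominator found in [DPP].

The proof is uniform enough to sieve for square-free $d$. Suppose that the ranks $r_a$ are $(4)$ or $(2,2)$ and that the $E_a$ are geometrically irreducible. Fix the parity of $D$ and a sign for each prime $p\mid S$. Let $\mathcal F_D$ be the set of monic square-free $d$ of degree $D$ for which the $\chi_d(p)$, $p\mid S$, are these signs. Normalize the complete $L$-function so that the central point is $x=1$. Then
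$$L(x,E_a\otimes\chi_d)=w_a(d)\,x^{N_a}L(1/x,E_a^\vee\otimes\chi_d).$$
For $\underline x=(x_1,\dots,x_t)$, put $L_p^\pm=\prod_{a\ge1}\det(1\mp|p|^{-1/2}x_a^{\deg p}\mathrm{Frob}_p\mid E_a)^{-1}$ and
$$Q_E(\underline x)=\prod_{v\mid S\infty}\prod_{a\ge1}L_v(x_a,E_a\otimes\chi_d)\cdot\prod_{p\nmid S}\frac{1+|p|(L_p^++L_p^-)/2}{1+|p|}.$$
This is independent of $d\in\mathcal F_D$, and is meromorphic near the closed unit polydisc.

Let $\mathcal I$ be the set of $I\subset\{1,\dots,t\}$ for which $\bigotimes_{a\in I}(\det E_a)^{2}$ is geometrically trivial. For such $I$, the product $w_I=\prod_{a\in I}w_a(d)$ is constant on $\mathcal F_D$. Write $E^I$ and $\underline x^I$ for the result of dualizing $E_a$ and inverting $x_a$ for all $a\in I$.

**Theorem 1.2.** — *There is an absolute constant $\eta>0$ such that, for every odd $q$ and uniformly for $|x_a|=1$,*
$$\frac1{|\mathcal F_D|}\sum_{d\in\mathcal F_D}\prod_{a=1}^tL(x_a,E_a\otimes\chi_d)=\sum_{I\in\mathcal I}w_I\prod_{a\in I}x_a^{N_a}\cdot Q_{E^I}(\underline x^I)+O_{q,E,S}(q^{-\eta D}).$$
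*At poles of individual terms, the sum is defined by continuity.*

This is the prediction of the recipe of [CFKRS].

**Corollary 1.3.** — *Let $E_1,E_2$ come from non-isotrivial elliptic curves over $\mathbb F_q(T)$, $q$ odd, and suppose $w_1=w_2=1$ on $\mathcal F_D$. The average over $\mathcal F_D$ of the product of the two central values is*

- *$4Q_E(1,1)+O(q^{-\eta D})$, with $Q_E(1,1)>0$, if the curves are not isogenous;*
- *$aD+b+O(q^{-\eta D})$, with constants $a>0$ and $b$, if $E_1=E_2$.*

Bui, Florea, Keating and Roditty-Gershon [BFKR] obtained the second moment with error $O(D^{1/2+\epsilon})$, and posed the mixed moment as a problem. Over $\mathbb Q$, Li [Li] obtained the second moment with a logarithmic saving. Homological stability gives power savings for moments of quadratic Dirichlet $L$-functions, but for large $q$ [BDPW, MPPR].

Let us outline the proof. The coefficients of $Z$ are traces of Frobenius on intersection cohomology. Locally this is the cohomology of a Nichols algebra $B$ [BFS, KS], a link already used for multiple Dirichlet series in [SW]. Each real root gives a class in $\mathrm{Ext}^2_B$, as in finite type [GK, MPSW]. We realize these classes as maps of sheaves and take their iterated cone, much as one takes the cone of a stabilization map in the tradition of [EVW]. This multiplies $Z$ by finitely many factors of the denominator. What remains has small cohomological degree and subexponential dimension, so Deligne's bound suffices for every $q$.

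**Remark.** We do not treat curves of higher genus or number fields, and we do not reach the square-root error expected in Theorem 1.2. The identity of [DPP] is not reproved. It is used in Lemma 3.1, to get the exact shape of the denominator.

## 2. Notation

We use $\overline{\mathbb Q}_2$-sheaves, which is no restriction by [Laf], and fix an isomorphism $\overline{\mathbb Q}_2\cong\mathbb C$. Cohomology is geometric. We use the theory of weights and perverse sheaves of [De, BBD] freely. For a bigraded space $N$ we put $P(N)=\sum\dim N^i_\nu\,u^i\mathbf x^\nu$. Inequalities between power series are coefficientwise.

## 3. Preliminaries

### 3.1. Degrees

We have $(\alpha_i,\alpha_i)=2$ and $\delta=\alpha_1+\dots+\alpha_4+2\alpha_5$. There are finitely many real roots modulo $\delta$, and in each of them $k_1,\dots,k_4$ differ by at most $1$.

An element $\nu=\sum k_i\alpha_i$ has *height* $|\nu|=\sum k_i$ and *bidegree* $(k_1+\dots+k_4,k_5)$. Its *coarse degree* in $\mathbb N^{t+1}$ is obtained by summing over the blocks. A degree is *even* if both entries of its bidegree are even.

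### 3.2. The sheaves

For a coarse degree $\nu$, let $X_\nu=X_\nu(U)$ be the variety of tuples $(m_1,\dots,m_t,d)$ of monic polynomials prime to $S$, with degrees $\nu$. We view its points as coloured divisors.

On the open set where $md$ is square-free, consider the tensor product of the fibres of $E_a$ at the roots of $m_a$ and of $E_0$ at the roots of $d$. Twist it by the quadratic Kummer sheaf of the resultant $\mathrm{Res}(m,d)$. Let $F_\nu$ be the intermediate extension, normalized to be perverse and pure of weight $0$. We define $H$ as $(-1)^{|\nu|}$ times its trace function, so that
$$Z(\mathbf x)=\sum_\nu(-1)^{|\nu|}\operatorname{tr}\big(\mathrm{Frob}\mid R\Gamma_c(X_\nu,F_\nu)\big)\mathbf x^\nu.\tag{1}$$

Intermediate extension commutes with étale pullback, external products and finite direct images. This gives the following properties.

**(a)** On pairs of disjoint divisors, addition is étale. It pulls $F$ back to $F\boxtimes F$, twisted by the Kummer sheaf of $\mathrm{Res}(m,d')\mathrm{Res}(m',d)$. So $H$ is multiplicative up to the factor $\chi_d(m')\chi_{d'}(m)$.

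**(b)** For square-free $d$, the sum over the $m_a$ in $Z$ is $\lambda_0(d)|d|^{-1/2}\prod_aL^S(x_a,E_a\otimes\chi_d)$, where $L^S$ omits the places dividing $S\infty$.

**(c)** For constant sheaves on $\mathbb A^1$, put $A^i_\mu=H^i_c(X_\mu,F_\mu)$. This is a representation of $G$, whose weight spaces are the groups $A^i$ for $t=4$. Scaling contracts $X_\mu$ to the divisor $\mu\cdot0$, so $A_\mu$ is also the cohomology of the costalk there. Hence $A^i_\mu$ is pure of weight $i$. If $|\mu|=1$, only $i=1$ occurs. If $|\mu|\ge2$, translation invariance and the support condition force $i\ge2$.

**(d)** A general $E$ is constant on each strict henselization of $U$. So the costalks of $F_\mu$ at the divisors $\mu z$, $z\in U$, form the lisse sheaves attached to the representations $A^i_\mu$. We write $\mathcal A_\mu$ for the sheaf with $i=2$. The stalks are dual to the costalks for $E^\vee$.

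**Lemma 3.1.** — *For a positive real root $\alpha$, the weight space $A^2_{2\alpha}$ is a line. Frobenius acts on it by $\varepsilon_\alpha q$, where $\varepsilon_\alpha=\pm1$, and $\varepsilon_\alpha=1$ if $q\equiv1\pmod4$.*

*Proof.* Take $q\equiv1\pmod 4$ and trivial sheaves on $\mathbb A^1$. By [Sa], the series (1) is then the axiomatic series. By [DPP, Theorem 8.1, Corollary 5.4], it is the value at $u=\sqrt q$ of a series
$$1+u(x_1+\dots+x_5)+u^2\sum a(\nu)\mathbf x^\nu+\cdots$$
that does not depend on $q$.

Let $Z_i^+$ be the part in which $\sum_{j\sim i}k_j$ is even. The functional equation in [DPP, §5] says that $(1-ux_i)Z_i^+$ is invariant under the reflection $\sigma_i$. Hence $a(2\alpha)=a(2\sigma_i\alpha)$ for $\alpha\ne\alpha_i$. Since $a(2\alpha_i)=1$, we get $a(2\alpha)=1$ for all $\alpha$. By purity, $\mathrm{Frob}^n$ has trace $q^n$ on $A^2_{2\alpha}$ for every $n$. For $q\equiv3\pmod4$, apply this to $q^2$. ∎

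We fix a generator $\xi_\alpha$ of this line.

### 3.3. Passage to $\mathbb C$

Consider constant sheaves on $\mathbb A^1$, with finitely many marked points $z_j$. All complexes we use are then built from a Kummer sheaf on the complement of the hyperplanes $T_i=T_{i'}$ and $T_i=z_j$. The operations involved are intermediate extension, restriction to flats, finite direct image, invariants and cones.

Lift the $z_j$ to the Witt vectors of $\overline{\mathbb F}_q$. The strata then have smooth compactifications with relative normal crossings boundary. By Abhyankar's lemma, these operations, the groups of morphisms, and $R\Gamma_c$ commute with specialization (cf. [BBD, §6.1]). So in this case we may compute over $\mathbb C$.

Let $B$ be the Nichols algebra on generators $e_1,\dots,e_5$ with braiding $e_i\otimes e_j\mapsto q_{ij}\,e_j\otimes e_i$, where $q_{i5}=1$ for $i\le4$ and all other $q_{ij}=-1$. The group $\mathrm{GL}(4)\times \mathrm{GL}(1)$ acts on $B$.

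We use the following theorem of Kapranov and Schechtman, the Verdier dual of [KS, Theorems 3.3.1 and 3.3.3]. *The locus in $X_\nu(\mathbb C)$ of divisors with exactly $j$ distinct real parts has $H^*_c(\,\cdot\,,F_\nu)$ concentrated in degree $j$. These groups form the degree $\nu$ part of the cobar complex of the graded dual $B^\vee$.*

Placing vertical strips side by side makes $\mathbf A=\bigoplus_\nu R\Gamma_c(X_\nu,F_\nu)$ a homotopy coherent associative algebra. The filtration by $j$ is multiplicative, and each graded piece lies in a single degree. So, for suitable square roots of the resultants in (a), $\mathbf A$ is equivalent as an algebra to the cobar algebra. In particular,
$$A=\mathrm{Ext}_B(\mathbb C,\mathbb C).$$
This algebra is braided graded commutative [MPSW], so classes in $A^2$ of even degree commute.

## 4. Cohomology of the Nichols algebra

### 4.1. Slope subalgebras

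**Lemma 4.1.** — *In five variables, the Hilbert series of $B$ is $\mathrm{Hilb}(\mathbf x)=f(\mathbf x^\delta)\prod_\alpha(1+\mathbf x^\alpha)$, over the positive real roots. The series $f$ converges in the unit disc.*

*Proof.* The braiding is of Cartan type, so $\mathrm{Hilb}/(1+x_i)$ is $\sigma_i$-invariant by Heckenberger's reflection theorem [He]. Thus the support of $\log\mathrm{Hilb}-\sum\log(1+\mathbf x^\alpha)$ is a Weyl-invariant subset of $\mathbb N^5$. An element $\nu$ of least height in an orbit has $(\nu,\alpha_i)\le0$ for all $i$, so it is a multiple of $\delta$.

The dimension of $B_\nu$ is the rank of a specialization of the Gram matrix of the generic quantum group. It is therefore at most $\dim U(\mathfrak n^+)_\nu$, which grows subexponentially. ∎

The next construction is modelled on the slope subalgebras of Neguț [Ne]. For homogeneous $b\in B$, call $\gamma\ne0$ a *left degree* of $b$ if $\Delta(b)$ has a non-zero component whose left factor has degree $\gamma$. Define right degrees in the same way.

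Given a real linear form $\theta$, the *slope* of $\gamma$ is $\theta(\gamma)/|\gamma|$. Let $B_{[a,a']}$ be spanned by the elements whose left degrees have slope $\ge a$ and whose right degrees have slope $\le a'$. At an open end, use strict inequality. Put $B_a=B_{[a,a]}$.

**Lemma 4.2.** — *Each $B_J$ is a subalgebra, $B_a$ is a braided Hopf algebra, and multiplication gives*
$$B_a\otimes B_{(a,a']}\cong B_{[a,a']}\cong B_{[a,a')}\otimes B_{a'}.$$
*The Hilbert series of $B_J$ is the product of those factors in Lemma 4.1 whose slope lies in $J$.*

*Proof.* Since $\Delta$ is multiplicative, $B_J$ is a subalgebra. For $b\in B_{[a,a']}$, let $\rho(b)$ be the part of $\Delta(b)$ whose left factor is scalar or has slope $a$. By coassociativity, $\rho(b)\in B_a\otimes B_{[a,a']}$.

The map $\rho$ is multiplicative and coassociative. It makes $B_a$ a braided Hopf algebra, and $B_{[a,a']}$ a Hopf module over it with coinvariants $B_{(a,a']}$. The fundamental theorem of Hopf modules gives the first isomorphism, and the second is symmetric.

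So the Hilbert series of $B_J$ is the product of those of the $B_a$, $a\in J$. To identify these, take $J=\mathbb R$, pass to logarithms and separate the slopes. ∎

Let $\theta_0=k_1+\dots+k_4-2k_5$. The non-zero $\theta_0$-slopes of roots have the form $\pm1/n$ or $\pm2/n$. For the four bidegrees $\gamma=(1,0),(1,1),(3,1),(2,1)$, define, using $\theta_0$,
$$K^{(1,0)}=B,\qquad K^{(1,1)}=K^{(3,1)}=B_{[-3/5,\,3/10]},\qquad K^{(2,1)}=B_{[-3/25,\,3/25]}.$$
These algebras are $\mathrm{GL}(4)$-stable.

They do not change when $\theta_0$ is moved along a short segment. Indeed, no root slope crosses an endpoint, so the Hilbert series is constant. In each degree, the subspace at one parameter contains the subspaces at nearby parameters, hence equals them.

From now on, fix such a perturbation $\theta$ that is injective on $\mathbb Z^5$. Degrees of equal slope are then proportional. For $a$ the slope of a real root $\beta$, Lemma 4.2 gives $B_a=\mathbb C[e_\beta]/(e_\beta^2)$, with $e_\beta$ of degree $\beta$.

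The slopes of real roots accumulate only at the slope of $\delta$. Remove them one at a time, from one end or the other. This gives an enumeration $\beta_1,\beta_2,\dots$ of all positive real roots and a chain
$$B=K_0\supset K_1\supset K_2\supset\cdots,$$
which we choose to contain the algebras $K^\gamma$.

In each degree the chain stabilizes at the slope algebra $K_\infty$ of $\delta$. The braiding is trivial on multiples of $\delta$, so $K_\infty$ is an ordinary connected Hopf algebra. By Milnor–Moore, its associated graded for the augmentation filtration is an enveloping algebra. Let $c_n$ be the dimension of the Lie algebra in degree $n\delta$. Then
$$f(z)=\prod_n(1-z^n)^{-c_n},\qquad P\big(\mathrm{Ext}_{K_\infty}(\mathbb C,\mathbb C)\big)\le\prod_n(1+u\mathbf x^{n\delta})^{c_n}.\tag{2}$$
In particular, $\sum c_n|z|^n<\infty$ for $|z|<1$.

### 4.2. The root classes

**Lemma 4.3.** — *The restriction of $\xi_\beta$ to $\mathbb C[e_\beta]/(e_\beta^2)$ is non-zero.*

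*Proof.* By Lemma 3.1, it suffices to find some class of degree $2\beta$ with this property. Rescaling products by a bicharacter does not affect the question, so we may assume $q_{ij}=\sqrt{-1}^{\,(\alpha_i,\alpha_j)}$.

Let $\mathcal O$ be the local ring of $\mathbb C[v]$ at $\varpi=v-\sqrt{-1}$. Let $\mathbf U=\mathbf U^-\otimes\mathbf U^0\otimes\mathbf U^+$ be the $\mathcal O$-subalgebra of the generic quantum group generated by $e_i,f_i,\kappa_i^{\pm1}$. It is stable under Lusztig's automorphisms $T_i$. We have $B=(\mathbf U^+/\varpi)/\mathfrak r$, where $\mathfrak r$ is the radical of Lusztig's form.

Let $a$ be the slope of $\beta$ and put $\vartheta=\theta-a|\cdot|$. Suppose $\vartheta(\delta)>0$. Then $\vartheta\circ w$ is dominant for some $w$, and we can arrange that $w\alpha_j=\beta$ for some $j$. The positive roots made negative by $w^{-1}$ have $\vartheta<0$.

Put $Y=T_w(e_j)$. We use three standard facts [Lu, 37.3.2, 38.2, 40.1], [HS]:

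- $Y\in\mathbf U^+$.
- $(Y^n,Y^n)=(e_j^n,e_j^n)$ for all $n$.
- On one side of the coproduct, all degrees of $Y$ are sums of $\beta$ and positive roots made negative by $w^{-1}$.

Applying the anti-automorphism that fixes the $e_i$ if necessary, we may take this side to be the right. Since $(Y,Y)$ is a unit, the image of $Y$ is a non-zero element of $B_a$, hence a multiple of $e_\beta$. If $\vartheta(\delta)<0$, use $-\vartheta$ and the left side.

Next, $Y^2$ is central modulo $\varpi$ up to signs, as in [DK]. Since $v+v^{-1}\equiv0$, the defining relations show that $e_j^2$ commutes up to sign, modulo $\varpi$, with each generator. The element $T_w^{-1}(f_i)$ is a homogeneous element of $\mathbf U^\pm$ times a monomial in the $\kappa_l$. Therefore $Y^2f_i\equiv\pm f_iY^2$.

Since $[Y^2,f_i]\in\mathbf U^0\mathbf U^+$, the triangular decomposition gives $[Y^2,f_i]\equiv0$ for either sign. By [Lu, 3.1.6], all left and right skew derivatives of $Y^2$ then lie in $\varpi\mathbf U^+$.

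These derivatives are adjoint to multiplication by the $e_i$. So $b\mapsto\varpi^{-1}(b,Y^2)\bmod\varpi$ is a well-defined functional on $\mathbf U^+/\varpi$, and it kills $e_i\mathfrak r+\mathfrak re_i$. It does not kill $Y^2\in\mathfrak r$, because $(e_j^2,e_j^2)$ is a unit times $1+v^2$.

The functional therefore defines an extension of $B$ by a one-dimensional trivial bimodule, in which the lift of $e_\beta$ has non-zero square. Its class in $\mathrm{Ext}^2_B(\mathbb C,\mathbb C)$ is the required one. ∎

The next lemma is needed only for the last assertion of Theorem 1.1. For each of the four bidegrees $\gamma$, let $Y_\gamma$ be the part of $K^\gamma$ of bidegree $\gamma$. By Lemma 4.2, it is an exterior power of the span of $e_1,\dots,e_4$.

**Lemma 4.4.** — *Let $R_\gamma$ be the coordinate ring of the cone of decomposable vectors in $Y_\gamma$. There is a $\mathrm{GL}(4)$-equivariant homomorphism $R_\gamma\to\mathrm{Ext}_{K^\gamma}(\mathbb C,\mathbb C)$. It identifies the quadratic part of $R_\gamma$ with $\mathrm{Ext}^2$ in bidegree $2\gamma$. Restriction from $A^2$ onto this part is surjective.*

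*Proof.* For $\gamma\ne(2,1)$, the $\theta_0$-slope of $\gamma$ is extreme among the roots of $K^\gamma$. For $\gamma=(2,1)$, the roots of $K^\gamma$ with $k_5\le2$ have bidegree $\gamma$ or $2\gamma$. In all cases, $\gamma+\gamma$ is the only non-trivial decomposition of $2\gamma$ into bidegrees occurring in $K^\gamma$. So $\mathrm{Ext}^2$ in bidegree $2\gamma$ is dual to the kernel of $Y_\gamma\otimes Y_\gamma\to K^\gamma$.

We show that this kernel is the Cartan square of $Y_\gamma$. This gives the first two assertions, and the third then follows from irreducibility and Lemma 4.3.

The kernel contains the Cartan square because $e_\beta^2=0$. If it also contained the irreducible representation $\Lambda^2Y_\gamma$, both products of the two highest weight basis vectors of $Y_\gamma$ would vanish. This contradicts Lemma 4.2. It remains to exclude the one-dimensional summand of $\mathrm{Sym}^2Y_\gamma$ when $\gamma=(2,1)$.

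Put $y_{i_1\dots i_n}=\mathrm{ad}(e_{i_1})\cdots\mathrm{ad}(e_{i_n})e_5$ for indices at most $4$, using braided commutators. These elements are alternating in the indices and are killed by the right skew derivations $\partial_1,\dots,\partial_4$. Also $\partial_5y_{i_1\dots i_n}=2^ne_{i_1}\cdots e_{i_n}$. So the $y_{ij}$ span $Y_\gamma$, and
$$\partial_5(y_{12}y_{34}+y_{34}y_{12})=4\,(y_{12}e_3e_4-e_1e_2y_{34}+y_{34}e_1e_2-e_3e_4y_{12}).$$
Modulo $\sum_{i\le4}Be_i$, this equals $-8y_{1234}$. That left ideal is a complement to $\bigcap_{i\le4}\ker\partial_i$, so the result is non-zero. ∎

### 4.3. A bound for Ext groups

Let $\Xi$ be a finite set of classes in $A^2$, each of a single even coarse degree. We say that $\Xi$ *covers* a real root $\beta$ if one of the following holds:

- $\xi_\beta$ lies in the span of $\Xi$;
- $\beta$ has one of the four bidegrees $\gamma$, and the elements of $\Xi$ of bidegree $2\gamma$ have no common zero on $\operatorname{Spec}R_\gamma$ other than the origin.

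Put
$$\Pi_m=\prod_{j>m}(1-u\mathbf x^{\beta_j})^{-1}\prod_n(1+u\mathbf x^{n\delta})^{c_n}.$$
In what follows, $B$-modules are coarsely graded, and $B$ lowers degrees.

**Proposition 4.5.** — *Suppose $\Xi$ covers $\beta_1,\dots,\beta_m$. There is a polynomial $C(u,\mathbf x)$, depending only on $\Xi$ and $m$, with the following property. Let $M$ be a complex of $B$-modules with finite-dimensional cohomology, such that each element of $\Xi$ acts with square zero on $\mathrm{Ext}_B(\mathbb C,M)$. Then*
$$P\big(\mathrm{Ext}_B(\mathbb C,M)\big)\le C\cdot\Pi_m\cdot P(H^*M).$$
*Moreover, $P(A)\le\Pi_0$.*

*Proof.* Write $K=K_{j-1}$, $K'=K_j$ and $e=e_{\beta_j}$. The coaction in Lemma 4.2 gives a skew derivation $\partial$ of $K$ with kernel $K'$, with $\partial e=1$ and $\partial^2=0$. After rescaling, $\partial(bb')=\partial(b)b'+\tau(b)\partial(b')$, where $\tau$ is scalar on each bidegree. In particular $K=K'\oplus K'e$.

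The maps $n\mapsto(b\mapsto bn)$ and $g\mapsto g(e)-e\,g(1)$ give a functorial exact sequence of $K$-modules
$$0\to M\to\mathrm{Hom}_{K'}(K,M)\to M'\to0.$$
Here $M'$ is $M$ shifted by $\beta_j$ and twisted by $\tau^{-1}$. The twist is undone by rescaling the graded pieces.

Put $N_j=\mathrm{Ext}_{K_j}(\mathbb C,M)$. By Shapiro's lemma we obtain a long exact sequence
$$\cdots\to N_{j-1}\xrightarrow{\ \zeta_j\ }N_{j-1}\to N_j\to N_{j-1}\to\cdots,\tag{3}$$
which is linear over $\mathrm{Ext}_K(\mathbb C,\mathbb C)$ up to scalars. By functoriality, $\zeta_j$ is multiplication by the class in $\mathrm{Ext}^1_K$ dual to $e$.

The slope of $\beta_j$ is extreme in $K$. So in degree $2\beta_j$, the algebras $K$ and $\mathbb C[e]/(e^2)$ have the same cobar complex. By Lemma 4.3, $\xi_{\beta_j}$ restricts to a non-zero multiple of $\zeta_j^2$.

By (3), a homogeneous class whose $r$-th power kills $N_{j-1}$ has $2r$-th power killing $N_j$. The elements of $\Xi$ commute. It follows that, for $j\le m$, $\zeta_j^{\,r}$ kills $N_{j-1}$ for some $r$ depending only on $\Xi$ and $m$. For the second kind of covering, first apply the Nullstellensatz in $R_\gamma$ at the stage $K^\gamma$, which contains $K_{j-1}$.

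Now $N_{j-1}/\zeta_jN_{j-1}$ embeds in $N_j$. Hence
$$P(N_{j-1})\le P(N_j)\sum_i(u\mathbf x^{\beta_j})^i,$$
where $0\le i<r$ for $j\le m$, and $i\ge0$ for $j>m$. Let $j\to\infty$, filter $M$ by degree, and use (2). The last assertion is the case $m=0$, $M=\mathbb C$. ∎

## 5. Koszul complexes

### 5.1. Construction

Let $\Sigma$ be a smooth connected scheme over a field containing $\mathbb F_q$. Suppose we are given pairwise disjoint maps $z_1,\dots,z_n:\Sigma\to U$, non-zero even coarse degrees $\mu_j$, and maps of lisse sheaves $\mathcal M_j\to z_j^*\mathcal A_{\mu_j}$.

For $J\subset\{1,\dots,n\}$, put $\mu_J=\sum_{j\in J}\mu_j$. Let $i_J:\Sigma\times X_{\nu-\mu_J}\to\Sigma\times X_\nu$ be the closed immersion that adds $\sum_{j\in J}\mu_jz_j$. Put
$$\mathcal P_J=i_{J*}\Big(\bigotimes_{j\in J}\mathcal M_j\boxtimes F_{\nu-\mu_J}\Big)[-2|J|].$$
Since $\mu_j$ is even, the resultants in (a) that involve $\mu_jz_j$ are squares. So, over divisors avoiding the $z_j$, properties (a) and (d) give tautological maps $\mathcal P_J\to\mathcal P_{J\setminus j}$.

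**Lemma 5.1.** — *These maps extend uniquely to a homotopy coherent commutative cube on $\Sigma\times X_\nu$.*

*Proof.* We suppress the shift by $\dim\Sigma$. Consider a divisor containing $\sum_J\mu_jz_j$ and having $c$ further points in its support. By (a), (c) and (d), the costalk of $F_\nu$ there lies in degrees $\ge c+2|J|$. So $i_J^!F_\nu$ lies in perverse degrees $\ge2|J|$.

Hence, for $J'\subset J$, there are no negative Ext groups from $\mathcal P_J$ to $\mathcal P_{J'}$. A morphism between them is a morphism of perverse sheaves whose source is an intermediate extension. It is therefore determined by its restriction to a dense open set. This gives uniqueness and commutativity. It also gives coherence, since the mapping spaces are discrete.

For existence, it suffices by pullback to treat $n=1$, $\Sigma=U$ and $\mathcal M_1=\mathcal A_\mu$. The perverse sheaf ${}^p\mathcal H^2(i^!F_\nu)$ has weights $\ge2$. Its weight $2$ subobject is pure, and is generically equal to $\mathcal A_\mu\boxtimes F_{\nu-\mu}$. By [BBD, 5.3.11], it contains $\mathcal A_\mu\boxtimes F_{\nu-\mu}$ as a direct summand. The inclusion is the required map. ∎

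Let $\mathcal K_\nu$ be the total cone of this cube. Its cohomology with compact supports along $X_\nu$ is lisse on $\Sigma$, since this holds at each vertex. When $\Sigma$ is a geometric point and $\mathcal M_j$ is spanned by a class $\xi_j$, we write
$$\mathbb H(\xi_1,\dots,\xi_n)=\bigoplus_\nu H^*_c(X_\nu,\mathcal K_\nu).$$

One more point $z$ and a class $\xi\in\mathcal A_{\mu,z}$ give an operator $\varphi_z(\xi)$ on this space. The space $\mathbb H(\xi_1,\dots,\xi_n,\xi)$ is an extension of the kernel of this operator by its cokernel.

As $z$ varies in $U\setminus\{z_j\}$, the operators form a map of lisse sheaves $\mathcal A_\mu\otimes\mathbb H\to\mathbb H$, with $\mathbb H$ constant. Therefore
$$\varphi_z(\xi)\ \text{depends only on the image of $\xi$ in the geometric coinvariants of }\mathcal A_\mu.\tag{4}$$

### 5.2. The local estimate

**Proposition 5.2.** — *Take constant sheaves on $\mathbb A^1$. Suppose $\Xi$ covers $\beta_1,\dots,\beta_m$, and every element of $\Xi$ occurs among the $\xi_j$. Then*
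$$P\big(\mathbb H(\xi_1,\dots,\xi_n)\big)\le C\cdot\Pi_m\cdot\prod_j(1+u\mathbf x^{\mu_j}),$$
*with $C$ as in Proposition 4.5.*

*Proof.* By §3.3 we may work over $\mathbb C$. Placing a vertical strip to the left of all the $z_j$ makes $\mathbf N=\bigoplus R\Gamma_c(X_\nu,\mathcal K_\nu)$ an $\mathbf A$-module. Here we use that the cube is compatible with (a), by its uniqueness.

Each vertex of the cube gives a free module of rank one. So $M=\mathbb C\otimes^L_{\mathbf A}\mathbf N$ satisfies $P(H^*M)\le\prod(1+u\mathbf x^{\mu_j})$. By bar–cobar duality, $M$ is a complex of $B$-modules and $\mathbb H=\mathrm{Ext}_B(\mathbb C,M)$ as $A$-modules.

Multiplication by $\xi_j$ on $\mathbb H$ agrees, up to a scalar in each degree, with $\varphi_z(\xi_j)$ for $z$ in the left strip. This is again (a), because $A^2_{\mu_j}$ is the costalk at $\mu_jz$.

Let $\mathbb H'$ be the space obtained by omitting the point $z_j$. On $\mathbb H'$ we have $\varphi_z(\xi_j)=\varphi_{z_j}(\xi_j)$, by (4). So $\varphi_z(\xi_j)$ kills the kernel and cokernel of $\varphi_{z_j}(\xi_j)$, and hence has square zero on $\mathbb H$. Now apply Proposition 4.5. ∎

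### 5.3. The global estimate

Fix $z_0\in U(\overline{\mathbb F}_q)$ and put $U'=U\setminus\{z_0\}$. Let $\sigma$ be the sum, over the geometric points of $\mathbb P^1\setminus U$, of the largest ramification break of $\bigoplus E_a$. Put $b(E)=\deg S+\lceil\sigma\rceil$.

**Lemma 5.3.** — *Let $j:X_\nu(U')\to X_\nu(U)$ be the inclusion. Let $F'_\nu$ be $F_\nu$ twisted by the Kummer sheaf of $m(z_0)^ad(z_0)^{a'}$, for integers $a,a'$. Then $R\Gamma_c(X_\nu(U),Rj_*F'_\nu)$ is concentrated in degree $0$. Its dimension is at most the coefficient of $\mathbf x^\nu$ in $\mathrm{Hilb}(\mathbf x)^{b(E)}$.*

*Proof.* The sheaf $Rj_*F'_\nu$ is perverse on an affine variety. By Artin vanishing, there is no cohomology in negative degrees.

On $X_\nu(\mathbb P^1)$, the $*$-extension across $z_0$ commutes with extension by zero across $S\infty$. Indeed, étale locally the sheaf is an external product of a factor for the points near $z_0$ and a factor for the other points, so the Künneth formula applies. Our complex is thus the ordinary cohomology of the affine variety $X_\nu(\mathbb P^1\setminus\{z_0\})$, with coefficients in the extension by zero of $F'_\nu$, which is perverse. So there is no cohomology in positive degrees either.

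Since $\chi=\chi_c$, the dimension is $\chi_c(X_\nu(U'),F'_\nu)$. Euler characteristics depend only on the reduction modulo the maximal ideal of $\overline{\mathbb Z}_2$. We may therefore ignore all twists by characters of $2$-power order.

By §3.3, the alternating sums of the stalks of the $F_\mu$ at $\mu z$ are given by the virtual $G$-character $1/\mathrm{Hilb}$. By Lemma 4.1 and (2), this character is $\mathrm{Sym}(\mathcal N)$, where
$$\mathcal N=\sum_\alpha(\psi^2\mathcal R_\alpha-\mathcal R_\alpha)-\sum_nc_n\mathcal R_{n\delta}.$$
Here $\alpha$ runs over real roots up to permutations within the blocks, and $\psi^2$ is the Adams operation. The representation $\mathcal R_\alpha$ is irreducible of extremal weight $\alpha$, and is minuscule by §3.1.

Stratify $X_\nu(U')$ by the multiplicities of the points. On each stratum, $F'_\nu$ is the external product of these stalks, up to the twists we ignore. So it has the same class in the Grothendieck group as the sum of the external symmetric powers of $\mathcal N(E)$.

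Put $b_\alpha=-\chi_c(U',\mathcal R_\alpha(E))$. The operation $\psi^2$ preserves ranks. It also preserves Swan conductors, because wild inertia has odd order and the Swan character is rational. The Künneth formula for symmetric powers now gives
$$\sum_\nu\chi_c(X_\nu(U'),F'_\nu)\,\mathbf x^\nu=\prod_\alpha(1+\mathbf x^\alpha)^{b_\alpha}\prod_n(1-\mathbf x^{n\delta})^{-c_nb_{n\delta}}.$$
By Grothendieck–Ogg–Shafarevich, $0\le b_\alpha\le b(E)\dim\mathcal R_\alpha$, for real and imaginary $\alpha$ alike. ∎

Identify the fibre of $\mathcal A_\mu$ at $z_0$ with $A^2_\mu$. Call a class *invariant* if it is fixed by the geometric monodromy, and *null* if its image in the coinvariants is zero. By purity, every class is the sum of an invariant class and a null class.

**Proposition 5.4.** — *Suppose $\Xi$ covers $\beta_1,\dots,\beta_m$ and consists of invariant classes and null classes. Let $\xi_1,\dots,\xi_n$ be invariant classes placed at distinct geometric points of $U$, and suppose they include all invariant elements of $\Xi$. Then*
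$$P\big(\mathbb H(\xi_1,\dots,\xi_n)\big)\le C'\cdot\Pi_m\cdot\mathrm{Hilb}^{b(E)}\cdot\prod_j(1+u\mathbf x^{\mu_j}),$$
*where the polynomial $C'$ depends only on $\Xi$ and $m$.*

*Proof.* Invariant classes are global sections, so the construction works over the space of all $n$-tuples of distinct points. The dimensions therefore do not depend on the points. Take $z_j=z_0+a_j\pi$ over $\overline{\mathbb F}_q(\!(\pi)\!)$, with distinct constants $a_j$.

Add the null elements of $\Xi$ at further points of this form. By (4) their operators vanish, so this can only increase $P(\mathbb H)$. Let $\mathcal K$ denote the enlarged complex, and $\Psi\mathcal K$ its nearby cycles at $\pi=0$.

Each vertex of the cube is a constant family, embedded by a closed immersion over $\overline{\mathbb F}_q[[\pi]]$. So $\Psi\mathcal K_\nu$ has the same cohomology with compact supports as $\mathcal K_\nu$.

Stratify $X_\nu(U)$ by the multiplicity $\mu$ of $z_0$, with strata $j_\mu:X_{\nu-\mu}(U')\to X_\nu(U)$. Then $\Psi\mathcal K_\nu$ is a successive extension of the complexes $Rj_{\mu*}j_\mu^!\Psi\mathcal K_\nu$. By (a) and the uniqueness of the cube,
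$$j_\mu^!\Psi\mathcal K_\nu\cong\mathcal L_\mu\otimes F'_{\nu-\mu},$$
where $\mathcal L_\mu$ is the costalk of $\Psi\mathcal K_\mu$ at $\mu z_0$. Lemma 5.3 gives
$$P(\mathbb H)\le P(H^*\mathcal L)\cdot\mathrm{Hilb}^{b(E)}.$$

The complex $\mathcal L_\mu$ depends only on the strict henselization of $U$ at $z_0$. We may therefore compute it for constant sheaves on $\mathbb A^1$. There, the map $\mathcal L_\mu\to R\Gamma_c(X_\mu,\Psi\mathcal K_\mu)$ is an isomorphism, since it is one at each vertex by (c). So Proposition 5.2 bounds $P(H^*\mathcal L)$. The factors coming from the null classes are absorbed into $C'$. ∎

## 6. Meromorphic continuation

*Proof of Theorem 1.1.* Apply the bound $P(A)\le\Pi_0$ with $t=4$. It shows that every weight $\nu$ of $A^2$ is a sum of two roots, so $(\nu,\nu)\le8$. If $i\ne j$ are outer nodes with $k_i\ge k_j$, then $2\alpha+\alpha_i-\alpha_j$ has norm at least $12$. Hence $\xi_\alpha$ is an extremal vector and generates an irreducible representation of $G$. By Lemma 3.1, the corresponding subsheaf of $\mathcal A_{2\alpha}$ is $\mathcal S_\alpha$, with Frobenius multiplied by $\varepsilon_\alpha q$.

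Fix a closed polydisc in $\Omega$ centred at $0$. Choose $m$ so that $\sqrt q\,|\mathbf x^{\beta_j}|\le1/2$ on it for $j>m$, and so that $\beta_1,\dots,\beta_m$ include all roots with $k_5\le1$.

For each of the sheaves $\mathcal S_{\beta_j}$, $j\le m$, put into $\Xi$ a basis of its null classes and a Frobenius eigenbasis of its invariants. An eigenbasis exists because $E$ is semisimple. This set $\Xi$ covers $\beta_1,\dots,\beta_m$.

Choose a large integer $e$, and a different closed point of $U$ of degree $e$ for each invariant element of $\Xi$. Place that class at all $e$ geometric points above its closed point. Let $n$ be the total number of marked points. By uniqueness of the cube, Frobenius acts on $\mathbb H$.

Only vertices $J$ that are unions of Frobenius orbits contribute to the trace. An orbit carrying a class of degree $\mu$ and eigenvalue $\lambda$ contributes the factor $-(\lambda\mathbf x^\mu)^e$. Hence
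$$\sum_\nu(-1)^{|\nu|}\operatorname{tr}\big(\mathrm{Frob}\mid R\Gamma_c(X_\nu,\mathcal K_\nu)\big)\mathbf x^\nu=\mathcal D_e(\mathbf x)Z(\mathbf x),\qquad\mathcal D_e=\prod\big(1-(\lambda\mathbf x^\mu)^e\big).$$

By Deligne's theorem applied at each vertex, the eigenvalues on $\mathbb H^i$ have modulus at most $q^{(i+n)/2}$. By Proposition 5.4, the power series $\mathcal D_eZ$ is therefore majorized by
$$q^{n/2}\,C'\cdot\Pi_m\cdot\mathrm{Hilb}^{b(E)}\cdot\prod_{j\le n}(1+u\mathbf x^{\mu_j})\,\Big|_{u=\sqrt q}.\tag{5}$$
This converges on the polydisc, so $Z$ is meromorphic in its interior.

Fix an irreducible hypersurface. For all large primes $e$, none of the functions $\lambda\mathbf x^\mu$ is identically equal to a primitive $e$-th root of unity on it. Then $\mathcal D_e$ and $\mathcal D_1$ have the same order along it. So $\mathcal D_1Z$ is holomorphic. The infinite product in the theorem converges in $\Omega$ and is divisible by $\mathcal D_1$. This proves the first two assertions.

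Now let the $E_a$ be geometrically irreducible. Remove from $\Xi$ the invariants of the sheaves $\mathcal S_\alpha$ with $k_5\le1$ and rank greater than $1$. Add a homogeneous basis of all null classes of bidegree $2\gamma$, for the four bidegrees $\gamma$. We must show that the roots of bidegree $\gamma$ are still covered.

Suppose not. The common zeros in $\operatorname{Spec}R_\gamma$ form a non-zero closed cone, stable under the centre of $G$. So they contain an eigenvector $\omega$ of this torus. Evaluation at $\omega$ kills all null classes. By Lemma 4.4, $\omega\otimes\omega$ is then fixed by the geometric monodromy.

Thus the subspace of $\bigoplus_{a\ge1}E^\vee_{a,z_0}$ defined by the decomposable vector $\omega$ is stable under both the monodromy and the centre. It is therefore a sum of blocks. So $\omega$ is a multiple of $e_\alpha$, where $\mathcal S_\alpha$ has rank one. But then $\xi_\alpha$ lies in the span of $\Xi$, and it does not vanish at $\omega$ by Lemma 4.3. This is a contradiction. ∎

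## 7. Applications

We now assume the hypotheses of Theorem 1.2. Let $E_0$ be the Kummer sheaf of $\pm$ a divisor of $S$, and let $W(\mathbf x)$ be the part of $Z(\mathbf x)$ with $d$ square-free. Put $x_I=\prod_{a\in I}x_a^{r_a}$.

Consider the polydisc $|x_a|\le1$, $|y|\le q^{-3/8}$. The factors in Theorem 1.1 with $k_5\ge2$ do not vanish there. After the permitted omissions, the product of the others is
$$\mathcal D(\mathbf x)=\prod_{I\in\mathcal I}(1-q\lambda_Ix_I^2y^2),\qquad|\lambda_I|=1.$$

### 7.1. The sieve

**Proposition 7.1.** — *There is an absolute constant $\eta>0$ such that, on $|x_a|\le1$, $|y|\le q^{-1/2+\eta}$, the function $\mathcal DW$ is a uniform limit of holomorphic functions.*

*Proof.* We sieve as in [Di]. Let $h$ be monic, square-free and prime to $S$. An *$h$-twist* of $E$ is obtained by removing the zeros of $h$ from $U$ and tensoring with Kummer sheaves of $\pm$ divisors of $h$: one for $E_0$, and a common one for $E_1,\dots,E_t$. This does not change $\mathcal A_\mu$ for even $\mu$. So the same $\Xi$ and $\mathcal D$ serve for all twists, while $b(E)$ increases by $\deg h$.

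Suppose $l\ge2$. By (c) and (d), a stalk at which $d$ has multiplicity $l$ lies in degrees $-i\le-2$, with weights at most $-i$. Also, $P(A)\le\Pi_0$ converges at $u=3^{-1/2}$, $x_a=1$, $y=3^{-3/8}$. So, on our polydisc,
$$\sum_{\underline k}\sum_{l\ge2}|H(p^{\underline k},p^l)|\,|y|^{l\deg p}\le c_0\,|p|^{-1}|y|^{2\deg p},\tag{6}$$
with $c_0$ absolute.

We have $W=\sum_h\mu(h)Z^{[h]}$, where $Z^{[h]}$ is the part of $Z$ with $h^2\mid d$. By (a) and (6), $Z^{[h]}$ is a combination of series $Z'$ of $h$-twists. The sum of the absolute values of its coefficients is $O_\epsilon(|h|^{-1+\epsilon}|y|^{2\deg h})$. It therefore suffices to prove
$$\mathcal DZ'\ll|h|^{1/2}\qquad\text{for }|x_a|=1,\ |y|=q^{-1/2+\eta}.\tag{7}$$

First take $|y|=q^{-3/8}$. We can choose the closed points in §6 prime to $h$, with $e\ll\log(2+\deg h)$. Each $|\lambda\mathbf x^\mu|$ equals $q^{1-3k_5/4}\ne1$, so $|\mathcal D_e|\gg1$. By (5), $Z'\ll|h|^c$, where
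$$c=1+\log_3\mathrm{Hilb}(1,1,1,1,3^{-3/8})$$
is absolute.

Next take $|y|=q^{-1/2-\epsilon}$. We recall Littlewood's proof of the Lindelöf bound. Each partial $L$-function that occurs is a polynomial of degree $N\ll1+\deg(dh)$. Its inverse roots have modulus at most $1$, and their $n$-th power sum is at most $\min(N,4q^{n/2})$ in modulus. For $|w|\le1$ and $0<r<1$ we have $r|1-w|^2\le|1-rw|^2$. Hence, for $|x|\le1$,
$$\log|L(x)|\le\frac N2\log\frac1r+\sum_n\min(N,4q^{n/2})\,r^n\le\epsilon'N+O_{\epsilon',q}(1),$$
for any $\epsilon'>0$, on taking $r$ close to $1$.

By (b), the square-free series of an $h$-twist is thus $O_\epsilon(|h|^\epsilon)$. Splitting off the square-full part of $d$ and using (6), we get $Z'\ll_\epsilon|h|^\epsilon$.

By Theorem 1.1, $\mathcal DZ'$ is holomorphic for $|y|\le q^{-3/8}$. The three circles theorem now gives (7), with $\eta$ depending only on $c$. ∎

### 7.2. The moments

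*Proof of Theorem 1.2.* Near the closed unit polydisc, the factor of $Q_E$ at $p\nmid S$ is
$$1+|p|^{-1}\operatorname{tr}\mathrm{Sym}^2\Big(\bigoplus_a x_a^{\deg p}\,\mathrm{Frob}_p\mid E_a\Big)+O(|p|^{-3/2}).$$
So $Q_E$ is a symmetric square $L$-function times an absolutely convergent product. This gives its continuation.

Detect the conditions defining $\mathcal F_D$ by averaging over the characters $d\mapsto\chi_d(g)$, $g\mid S$. The same averaging gives $|\mathcal F_D|=\kappa q^D+O(q^{D/2})$ with $\kappa>0$. Let $M_D(E;\underline x)$ be the left side of the theorem.

By (b), Proposition 7.1 and Cauchy's theorem,
$$M_D(E;\underline x)=\sum_{I\in\mathcal I}c_I(\underline x)\,(\lambda_Ix_I^2)^{\lfloor D/2\rfloor}+O(q^{-\eta D})\tag{8}$$
on the unit torus, wherever the numbers $\lambda_Ix_I^2$ are distinct. The error is an integral over $|y|=q^{-1/2+\eta}$, where $|\mathcal D|\gg1$. It is therefore uniform, and the main term extends continuously to the whole torus.

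The coefficient $c_\emptyset$ is a residue. It is holomorphic in the open polydisc and continuous up to generic points of the torus. For small $\underline x$, the term $I=\emptyset$ dominates. For such $\underline x$ we also have $M_D\to Q_E$, by dominated convergence. Indeed, the symbols $\chi_d(p)$, $p\nmid S$, become independent as $D\to\infty$. Each is $0$ with probability $1/(|p|+1)$, and takes the two signs equally often. Hence $\lambda_\emptyset=1$ and $c_\emptyset=Q_E$.

It remains to find the other terms. The integer $N_a-r_aD$ is constant. By the product formula for root numbers [Lau], $w_a(d)$ is a constant times $\prod_{p\mid d}\det(\mathrm{Frob}_p\mid E_a)$. To see this, note that the local factors at $S\infty$ are fixed on our family. Since $r_a$ is even, the Gauss sums at the primes $p\mid d$ multiply to $(-1/d)^{r_a/2}$, which depends only on the parity of $D$.

For $I\in\mathcal I$, the sheaf $\bigotimes_I\det E_a$ is a constant twist of the Kummer sheaf of a divisor of $S$. So $w_I$ is a constant times $\omega_I^D$, with $|\omega_I|=1$. Thus
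$$M_D(E;\underline x)=w_I\prod_{a\in I}x_a^{N_a}\cdot M_D(E^I;\underline x^I).$$
Expand both sides by (8), for generic $\underline x$. Distinct unimodular exponentials in $D$ are linearly independent modulo $o(1)$. So the term $I$ on the left equals the term $\emptyset$ on the right, which is the asserted one. ∎

*Proof of Corollary 1.3.* The sheaves $E_a$ are self-dual with trivial determinant, and are geometrically irreducible [De, 3.5.5]. At $\underline x=(1,1)$, all local factors of $Q_E$ are positive. By Deligne's theorem, the $L$-functions of $\mathrm{Sym}^2E_1$, $\mathrm{Sym}^2E_2$ and $E_1\otimes E_2$ do not vanish at the edge of the critical strip. Only the last can have a pole at our point, and it has one exactly when $E_1\cong E_2$. By the isogeny theorem, this happens exactly when the curves are isogenous.

So for non-isogenous curves, $Q_E$ is regular and positive at $(1,1)$, and the four terms in Theorem 1.2 are equal there.

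If $E_1=E_2$, then $Q_E=g(x_1,x_2)/(1-x_1x_2)$, with $g$ holomorphic near $(1,1)$ and $g(1,1)>0$. Let $\underline x\to(1,1)$ in Theorem 1.2. The limit is $2g(1,1)N_1$ plus a constant, and $N_1-2D$ is constant. ∎
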